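\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}

\def\re{{\mathbb R}}
\def\K{{\mathbb K}}
\def\M{{\widetilde M}}
\def\la{\lambda}
\def\ga{\gamma}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[]{On D'Atri spaces without conjugate points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract} Let $M$ be a complete Riemannian manifold of finite volume without conjugate points.
We show that if the local geodesic symmetries of $M$ preserve volume, then $M$ is locally symmetric.
Knieper, Park and Peyerimhoff \cite{KPP} obtained this for closed manifolds of rank one with continuous
horospherical mean curvature. The proof uses two results which need no hypothesis on the geodesic symmetries:
each de Rham factor of the universal covering is symmetric or has a discrete isometry group, and every
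Killing 2-tensor on $M$ is parallel.
\end{abstract}

\maketitle

\section{Introduction} This paper deals with the rigidity of complete connected Riemannian manifolds $M$
of finite volume without conjugate points. We write $\M$ for the universal covering, $SM$ for the unit sphere
bundle, $\phi_t$ for the geodesic flow and $\ga_v$ for the geodesic with initial velocity $v$.

Given $v\in SM$, let $A_v(t)$ be the solution of the matrix Jacobi equation $\ddot A+RA=0$ with $A(0)=0$ and
$\dot A(0)=I$, written in a parallel orthonormal frame of $\dot\ga_v^{\perp}$. The {\it volume density} in polar
coordinates is
\[f_v(t):=\det A_v(t).\]
The manifold is a {\it D'Atri space} if its local geodesic symmetries $\exp_x(w)\mapsto\exp_x(-w)$ preserve volume,
that is, if $f_v(t)=f_{-v}(t)$ for small $t$.

These spaces were introduced by J. D'Atri and H. Nickerson \cite{DN}. They include the locally symmetric spaces of any rank,
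the naturally reductive spaces, and the {\it harmonic} manifolds, for which $f_v$ is independent of $v$.
A long-standing question asks whether every D'Atri space is locally homogeneous, see the survey \cite{KPV}.

Most of the known global results concern the harmonic case. A closed harmonic manifold is locally symmetric if its fundamental group
is finite \cite{Sz1}, if it has negative curvature \cite{FL,BFL,BCG}, or more generally if it has no focal points or a
Gromov hyperbolic fundamental group \cite{Kn}. The same holds for locally homogeneous harmonic manifolds of finite volume
\cite{He}. For D'Atri spaces, G. Knieper, J. Park and N. Peyerimhoff \cite{KPP} recently obtained:

\begin{Theorem} Let $M$ be a closed D'Atri space without conjugate points. Suppose that $M$ has rank one and that the mean
curvature of the horospheres is a continuous function on $SM$. Then $M$ is locally symmetric of negative curvature.
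\label{kpp}
\end{Theorem}

Here rank one means that the two Green subbundles are transversal somewhere. The proof leads to an Anosov flow, to which
\cite{FL,BFL,BCG} apply. This route is closed in higher rank, and we know of no higher rank rigidity theorem that assumes
only the absence of conjugate points. Our main result removes both additional hypotheses, as well as compactness.

\bigskip

\noindent {\bf Theorem A.} {\it Let $M$ be a complete D'Atri space of finite volume without conjugate points.
Then $M$ is locally symmetric.}

\bigskip

In particular the homogeneity question has a positive answer for these manifolds. Neither finite volume nor the absence of conjugate points can be omitted.
The non-symmetric Damek--Ricci spaces \cite{DR} are D'Atri spaces without conjugate points, and compact quotients of the
three-dimensional Heisenberg group are D'Atri spaces which are not locally symmetric.

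Our substitute for hyperbolicity comes from the work of N. Dairbekov and G. Paternain on the cohomological equation \cite{DP}.
They use a Green subbundle, which is only measurable, to write the index form along an orbit as a square plus a boundary term.
Invariance of the Liouville measure removes the boundary term, and the geometric conclusion is read off from the vanishing
of the square. We apply this idea to whole vector spaces of Jacobi fields, on which the boundary term becomes a monotone
quadratic form. Its index and its determinant then give the following theorem, in which no D'Atri condition appears.

\bigskip

\noindent {\bf Theorem B.} {\it Let $M$ be a complete manifold of finite volume without conjugate points.
Then every non-flat irreducible de Rham factor of $\M$ either is a symmetric space of non-compact type or has a discrete
isometry group. In particular, if $M$ is locally homogeneous, then it is locally symmetric.}

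\bigskip

For non-positive curvature this is a theorem of P. Eberlein \cite{E2}. B. Farb and S. Weinberger \cite{FW} proved that a closed
aspherical manifold whose universal covering has a non-discrete isometry group is locally symmetric, provided that it is
smoothly irreducible and its fundamental group has no non-trivial normal abelian subgroup. For general closed aspherical
manifolds they obtain an orbibundle, which need not be a local Riemannian product. Warped products without conjugate
points were studied by C. Croke and B. Kleiner \cite{CK}.

To deduce Theorem A we must exclude the factors with discrete isometry group. We start from the functional equation
for the volume density which Y. Nikolayevsky \cite{Ni} found for harmonic manifolds. We show that it forces the metric in polar coordinates to satisfy algebraic
equations. As a result, curvature invariants oscillate only a bounded number of times along certain arcs of arbitrarily large spheres.
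On a factor with discrete isometry group this is possible only if the geodesic flow is completely integrable. The factor then covers
a torus, and we reach a contradiction using the theorem of D. Burago and S. Ivanov \cite{BI} that Riemannian tori without
conjugate points are flat. The results of \cite{FL,BFL,BCG} are not used.

\subsection{Quadratic first integrals} A symmetric 2-tensor $K$ is a {\it Killing tensor} if $(\nabla_vK)(v,v)=0$ for all $v$.
Equivalently, $K(v,v)$ is a first integral of the geodesic flow. The proof of Theorem B applies the next result to the
Casimir element of a Lie algebra of Killing fields.

\bigskip

\noindent {\bf Theorem C.} {\it Let $M$ be a complete manifold of finite volume without conjugate points.
Then every Killing 2-tensor on $M$ is parallel.}

\bigskip

On closed manifolds of non-positive curvature, results of this kind follow in all degrees from Bochner type formulas,
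see \cite{DS,HMS}. We do not know whether Theorem C holds in higher degrees.

The three theorems are proved in the order stated. Theorem A relies on Theorem B, Theorem B relies on Theorem C,
and Theorem C needs only Section \ref{prelim}.

\section{Preliminaries}\label{prelim}

Throughout, $N$ is a complete simply connected manifold without conjugate points, of dimension $n\geq 2$.
Thus every $\exp_x$ is a diffeomorphism. A {\it lattice} is a discrete group $\Gamma$ of isometries of $N$, possibly with torsion,
such that $N/\Gamma$ has finite volume. The Liouville measure $\mu$ then induces a finite $\phi$-invariant measure
on $SN/\Gamma$.

\subsection{Green subbundles} We recall some standard facts, see \cite{Gr,E1,EO}. For $v\in SN$ and $t\neq 0$ define
$S_t(v):v^\perp\to v^\perp$ by $S_t(v)w=\dot J(0)$, where $J$ is the Jacobi field along $\ga_v$ with $J(0)=w$ and $J(t)=0$.
The map $S_t(v)$ is symmetric and continuous in $v$. For $0<s<t$ we have $S_t\leq S_{-1}$ and
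\[S_t(v)-S_s(v)=\int_s^t(A_v^*A_v)^{-1}(\tau)\,d\tau.\]
Hence $S_t$ increases to a limit $S$ as $t\to+\infty$. The graph of $S$ is the stable {\it Green subbundle}.

The field $S$ is Borel measurable and invariant under isometries. It is locally bounded, because $S_1\leq S\leq S_{-1}$.
Along each geodesic it is a smooth solution of the Riccati equation $\dot S+S^2+R=0$. None of this requires a curvature bound.

If $J\neq0$ is a normal Jacobi field with $J(0)=0$, then $|\dot J(0)|^2\leq|J(t)|^2\,\tr\,(A_v^*A_v)^{-1}(t)$ for $t>0$. The existence of $S$ therefore gives
\begin{equation}\label{diverge}
\int_1^\infty|J(t)|^{-2}\,dt<\infty.
\end{equation}

\subsection{An identity along orbits} For normal Jacobi fields along a geodesic put
\[DJ:=\dot J-SJ,\qquad b(J_1,J_2):=\langle DJ_1,J_2\rangle.\]
The Jacobi and Riccati equations give
\begin{equation}\label{adjoint}
\frac{d}{dt}DJ=-S\,DJ,
\end{equation}
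and consequently
\begin{equation}\label{square}
\frac{d}{dt}\,b(J_1,J_2)=\langle DJ_1,DJ_2\rangle.
\end{equation}
This is the orbitwise identity in the proof of \cite[Theorem 3.1]{DP}, specialized to geodesic flows and Jacobi fields.
The skew part of $b$ is the Wronskian, which is independent of $t$:
\[b(J_1,J_2)-b(J_2,J_1)=\omega(J_1,J_2):=\langle\dot J_1,J_2\rangle-\langle J_1,\dot J_2\rangle.\]

Our boundary terms need not be integrable, so we use the invariance of the measure in the following form.

\begin{Lemma}\label{monotone} Let $\Sigma\subset SN$ be a closed set invariant under $\phi$ and a lattice $\Gamma$, and let
$\nu$ be a finite $\phi$-invariant measure on $\Sigma/\Gamma$. If a $\Gamma$-invariant Borel function $F:\Sigma\to\re$
is non-decreasing along orbits, then it is constant along $\nu$-almost every orbit.
\end{Lemma}

\begin{proof} For each integer $k>0$ the function $\arctan F\circ\phi_k-\arctan F\circ\phi_{-k}$ is non-negative and has
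integral zero.
\end{proof}

The integration of Riccati solutions against an invariant measure goes back to E. Hopf \cite{Ho}. Monotone quadratic
forms are also a familiar tool in the study of Lyapunov exponents, see \cite{W}.

\subsection{Polynomial integrals} Fix a lattice $\Gamma$. By a {\it polynomial integral} we mean a smooth function $P$ on $TN$
which is invariant under $\Gamma$ and the geodesic flow, and is a polynomial of bounded degree on the fibres. Its homogeneous
components are again polynomial integrals.

For $v\in S_xN$ let $Z(v)$ be the gradient of $P|_{S_xN}$ at $v$, and let $\dot Z(v)$ be minus the horizontal gradient of $P$.
The Hamiltonian vector field of $P$ commutes with the geodesic flow, so it projects to a Jacobi field along $\ga_v$.
The tangential part of this field is parallel. Its normal part is $Z(\phi_tv)$, with derivative $\dot Z(\phi_tv)$.

\begin{Lemma}\label{integrals} Let $P$ be a polynomial integral.
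\begin{enumerate}
\item If $Z(v)=0$, then $\dot Z(v)=0$.
\item $\langle\dot Z,Z\rangle\geq\langle S_tZ,Z\rangle$ on $SN$ for all $t>0$.
\item $P$ and $Z$ are bounded on $SN$.
\item Any two polynomial integrals Poisson commute.
\end{enumerate}
\end{Lemma}

\begin{proof} Apply Lemma \ref{monotone} to $F=b(Z,Z)$. By \eqref{square},
\[\dot Z=SZ\quad\mbox{almost everywhere}.\]
Since $S$ is locally bounded and $Z,\dot Z$ are continuous, each point has a neighbourhood on which $|\dot Z|\leq C|Z|$.
This gives (1). The inequality (2) holds almost everywhere because $S\geq S_t$, and both of its sides are continuous.

The function $x\mapsto\max_{S_xN}P$ is locally Lipschitz. Where it is differentiable, its gradient equals the horizontal
gradient of $P$ at a maximizing vector, and this vanishes by (1). So the maximum is constant, and likewise the minimum.
Polynomials of bounded degree which are uniformly bounded on the unit sphere have uniformly bounded gradients there.
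This proves (3).

On $SN$ the Poisson bracket of two homogeneous integrals is $\pm\omega(Z_1,Z_2)$. It vanishes almost everywhere since $S$
is symmetric. Now (4) follows by continuity and homogeneity.
\end{proof}

\subsection{The density of a D'Atri space} Suppose that $N$ is a D'Atri space. By a theorem of Z. Szab\'o \cite{Sz2} the metric
is real analytic in normal coordinates. Moreover
\begin{equation}\label{invariant}
f_{\phi_sv}(t)=f_v(t)\qquad\mbox{for all }s,t\in\re,
\end{equation}
see Lemma \ref{density} in the appendix. Since $f_v(t)/t^{n-1}$ is the Jacobian of $\exp_x$ at $tv$, we have for small $t$
\begin{equation}\label{taylor}
f_v(t)=t^{n-1}\sum_{j\geq0}P_j(v)\,t^j,
\end{equation}
where $P_j$ is a homogeneous polynomial of degree $j$ on each fibre. By \eqref{invariant} the $P_j$ are polynomial integrals for any lattice.

For $s,t>0$ the Jacobi tensor along $\ga_v$ which vanishes at $s$ with derivative $I$ is
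\[t\mapsto A_v(t)\left(\int_s^t(A_v^*A_v)^{-1}(\tau)\,d\tau\right)A_v^*(s).\]
Taking determinants and using \eqref{invariant}, we obtain the functional equation of \cite{Ni}:
\begin{equation}\label{functional}
\det\int_s^t(A_v^*A_v)^{-1}(\tau)\,d\tau=\frac{f_v(t-s)}{f_v(s)f_v(t)}.
\end{equation}

\section{Proof of Theorem A}

By a {\it curvature invariant} we mean a function on $N$ obtained by completely contracting a tensor product of covariant
derivatives $\nabla^jR$, $j\geq0$, of the curvature tensor.

\begin{Theorem}\label{variation} Let $N$ be a D'Atri space and $x\in N$. Let $y=(\theta,\eta)\mapsto v(y)$ be an analytic
parametrization of an open subset of $S_xN$ by an open box $Q=Q_1\times Q_2\subset\re\times\re^{n-2}$. Assume that $f_{v(y)}$
does not depend on $\theta$, and let $\psi$ be a curvature invariant. Then for almost every $\eta\in Q_2$ and every compact interval
$I\subset Q_1$,
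\[\sup_{t>0}\int_I\left|\frac{\partial}{\partial\theta}\arctan\psi\big(\exp_x(tv(\theta,\eta))\big)\right|d\theta<\infty.\]
\end{Theorem}

\begin{proof} Let $\mathcal O$ be the integral domain of real analytic functions of $(y,t)\in Q\times(0,\infty)$, and let
$\mathcal F$ be its field of fractions. Let $\mathcal R\subset\mathcal O$ be the subring of finite sums
\[\sum_ia_i(\theta,\eta)\,e_i(\eta,t)\]
with $a_i$ and $e_i$ analytic, and let $\K\subset\mathcal F$ be the field of fractions of $\mathcal R$.

In the coordinates $(y,t)\mapsto\exp_x(tv(y))$ the metric is $dt^2+\sum G_{ij}(y,t)\,dy^idy^j$. We first show that
{\it the entries of $G$ are algebraic over $\K$}. Put
\[B(y,t):=\int_1^tG^{-1}(y,\tau)\,d\tau.\]
We have $G=e^*A_v^*A_ve$, where $e=\partial v/\partial y$. So \eqref{functional} becomes
\begin{equation}\label{detB}
\det\big(B(y,t)-B(y,s)\big)=\frac{f_{v(y)}(t-s)}{\det(e^*e)(y)\,f_{v(y)}(s)\,f_{v(y)}(t)}.
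\end{equation}
For fixed $s$ the right hand side belongs to $\K$, and so do the entries of $B(y,s)$.

Let $\mathbb L\subset\mathcal F$ be the field generated by $\K$ and the entries of $B$, and suppose that it is not algebraic over $\K$.
A finitely generated transcendental extension in characteristic zero has a non-zero derivation which vanishes on the ground field.
Let $\delta:\mathbb L\to\mathcal F$ be such a derivation. Then $\Xi:=\delta B$ is a non-zero symmetric matrix. After multiplying
$\delta$ by a common denominator we may assume that $\Xi$ has entries in $\mathcal O$.

We now omit $y$ from the notation. For $s\neq t$ the matrix $B(t)-B(s)$ is definite. Applying $\delta$ to \eqref{detB}, with $s$
fixed, gives
\[\tr\big[(B(t)-B(s))^{-1}\,\Xi(t)\big]=0.\]
This holds for all $s\neq t$. Next fix $t$ and read it as an identity between functions of $(y,s)$. The entries of $B(t)$ and
$\Xi(t)$ are now functions of $y$ alone, so they lie in $\K$, and we have an identity in $\mathbb L$. Applying $\delta$ again gives
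\[\tr\big[(B(t)-B(s))^{-1}\,\Xi(s)\,(B(t)-B(s))^{-1}\,\Xi(t)\big]=0.\]
Multiply by $(t-s)^2$ and let $s\to t$. Since $\partial_tB=G^{-1}$, we obtain
\[\tr\big[(G^{1/2}\,\Xi\,G^{1/2})^2\big]=0.\]
The matrix $G^{1/2}\,\Xi\,G^{1/2}$ is real and symmetric, so $\Xi=0$. This contradiction shows that the entries of $B$ are algebraic over $\K$.

The field $\K$ is closed under partial differentiation. Differentiating minimal polynomials, we see that its algebraic closure in
$\mathcal F$ has the same property. This closure therefore contains the entries of $G=(\partial_tB)^{-1}$ and all their derivatives.
In coordinates, $\psi$ is a rational function of these. Thus there are $r_0,\dots,r_d\in\mathcal R$ with $r_d\neq0$ and
\begin{equation}\label{poly}
\sum_{j=0}^dr_j\,\psi^j=0.
\end{equation}

For almost every $\eta$ the function $r_d(\cdot,\eta,\cdot)$ is not identically zero. Fix such an $\eta$. By the definition of
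$\mathcal R$, the functions
\[\theta\mapsto\sum_{j=0}^dr_j(\theta,\eta,t)\,\ell^j,\qquad t>0,\ \ell\in\re,\]
all belong to one finite dimensional space of analytic functions on $Q_1$. There is a number $m$ such that the non-zero elements of this space have at most $m$ zeros in $I$.
Otherwise compactness of the unit sphere of the space and Rolle's theorem would produce a non-zero element with a zero of infinite order.

For $t$ outside a discrete set we have $r_d(\cdot,\eta,t)\not\equiv0$, and then the displayed function vanishes identically for at most $d$ values
of $\ell$. By \eqref{poly}, the function $\psi(\cdot,\eta,t)$ takes every other value at most $m$ times on $I$. Hence the total variation of
$\arctan\psi(\cdot,\eta,t)$ on $I$ is at most $\pi m$. By continuity this holds for all $t>0$.
\end{proof}

\begin{Proposition}\label{fullrank} Let $N$ be a D'Atri space whose isometry group is discrete and contains a lattice $\Gamma$.
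Then there are $n-1$ of the integrals $P_j$ in \eqref{taylor} whose restrictions to some sphere $S_xN$ have independent
differentials at some point.
\end{Proposition}

\begin{proof} Let $k$ be the maximal rank of the differentials of the $P_j$ along the spheres, and suppose that $k<n-1$. By analyticity
this rank is attained on an open set $\mathcal U\subset SN$ of full measure. Near a point of $\mathcal U\cap S_xN$ we can choose
analytic coordinates $(\theta,\eta)$ on $S_xN$ with $k$ of the $P_j$ among the coordinates $\eta$. By maximality no $P_j$ depends on $\theta$.
So neither does $f_v$, and Theorem \ref{variation} applies in these coordinates.

By Lemma \ref{coordinates} there are curvature invariants $\psi_1,\dots,\psi_n$ whose differentials are independent on some closed ball.
Let $\Omega\subset N$ be the union of the $\Gamma$-translates of this ball. The $\psi_i$ are $\Gamma$-invariant, so there is a constant $C$ with
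\begin{equation}\label{immersion}
|w|\leq C\sum_{i=1}^n|d(\arctan\psi_i)(w)|\qquad\mbox{for all }w\in T_zN,\ z\in\Omega.
\end{equation}
Let $\chi$ be the characteristic function of $\Omega$. By Birkhoff's theorem the set
\[\mathcal G:=\left\{v\in SN:\ \liminf_{T\to\infty}\frac1T\int_0^T\chi(\ga_v(t))\,dt>0\right\}\]
has positive measure. By Fubini's theorem we can choose $x$, coordinates as above, a value of $\eta$ and a compact interval $I$ with two properties:
the conclusion of Theorem \ref{variation} holds for $\psi_1,\dots,\psi_n$, and $v_\theta:=v(\theta,\eta)$ lies in $\mathcal G$ for a set of
$\theta\in I$ of positive measure.

Let $J_\theta(t)=\partial_\theta\exp_x(tv_\theta)$. This is a non-zero normal Jacobi field which vanishes at $t=0$. By \eqref{immersion} and
Theorem \ref{variation},
\[\sup_{t>0}\int_I\chi(\ga_{v_\theta}(t))\,|J_\theta(t)|\,d\theta<\infty.\]
Averaging in $t$ and using Fatou's lemma, we find that for almost every $\theta\in I$,
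\[\liminf_{T\to\infty}\frac1T\int_0^T\chi(\ga_{v_\theta}(t))\,|J_\theta(t)|\,dt<\infty.\]
On the other hand, \eqref{diverge} shows that $\{t>0:|J_\theta(t)|\leq L\}$ has finite measure for every $L$. So this lower limit is
infinite whenever $v_\theta\in\mathcal G$, which is a contradiction.
\end{proof}

\subsection{Proof of Theorem A} By Theorem B we can write $\M=N_0\times N$, where $N_0$ is the product of the Euclidean and the symmetric de Rham
factors, and $N$ has a discrete isometry group. We must show that $N$ is a point. Suppose it is not. Then $N$ is a D'Atri space without
conjugate points of dimension $n\geq2$.

By the uniqueness of the de Rham decomposition, $\pi_1(M)$ preserves the splitting. Let $\Gamma$ be its image in the isometry group of $N$,
and let $\Gamma_1$ be the kernel, which acts on $N_0$. The product of fundamental domains for $\Gamma_1$ and $\Gamma$ is a fundamental domain for
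$\pi_1(M)$. Hence $\Gamma$ is a lattice.

Let $u:SN\to\re^{n-1}$ be the map whose components are the integrals given by Proposition \ref{fullrank}. Its image has non-empty interior.
Each regular level $\Lambda_c=u^{-1}(c)$ carries the measure $\mu_c=\mu/dc$, and
\[\int\mu_c(\Lambda_c/\Gamma)\,dc\leq\mu(SN/\Gamma)<\infty.\]
By Sard's theorem we may therefore fix a regular value $c$ such that $\Lambda_c\neq\emptyset$ and $\mu_c(\Lambda_c/\Gamma)<\infty$.

Apply Lemma \ref{integrals}(1) to the linear combinations of the components of $u$. It shows that at each point of $\Lambda_c$ their
differentials remain independent after restriction to the sphere. Thus the projection $\Lambda_c\to N$ is a local diffeomorphism.
It is proper, so it is a finite covering. Since $N$ is simply connected, a component $\Lambda$ of $\Lambda_c$ projects diffeomorphically onto $N$.
The stabilizer $\Gamma_0$ of $\Lambda$ has finite index in $\Gamma$.

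Consider the geodesic vector field and the Hamiltonian vector fields of our $n-1$ integrals. By Lemma \ref{integrals}(4) these $n$ fields
commute, are tangent to $\Lambda$ and preserve $\mu_c$. Their projections to $N$ are everywhere independent. The projections are also bounded,
by Lemma \ref{integrals}(3), and hence complete. We obtain a locally free action of $\re^n$ on $\Lambda\cong N$. It is simply transitive because $N$
is connected and simply connected.

The group $\Gamma_0$ commutes with this action, so it is a discrete group of translations. The measure $\mu_c$ is a Haar measure, and it is
finite on $\Lambda/\Gamma_0$. Therefore $N/\Gamma_0$ is a torus. It has no conjugate points, so it is flat by \cite{BI}. This contradicts the
discreteness of the isometry group of $N$.

\qed

\section{Proof of Theorem B}

We begin with abelian algebras of Killing fields. Their elements are not assumed to be bounded or to descend to the quotient.

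\begin{Proposition}\label{abelian} Let $\Gamma$ be a lattice and let $\mathfrak a$ be an abelian Lie algebra of Killing fields on $N$ which is
normalized by $\Gamma$. Then every element of $\mathfrak a$ is parallel.
\end{Proposition}

\begin{proof} Given $v\in SN$ and $\xi\in\mathfrak a$, let $J_\xi$ be the normal component of $\xi$ along $\ga_v$. It is a Jacobi field with
$\dot J_\xi(0)=\nabla_v\xi$. Since $\nabla\xi$ is skew symmetric,
\[\omega(J_\xi,J_\zeta)=\langle\nabla_v\xi,\zeta\rangle-\langle\xi,\nabla_v\zeta\rangle=\langle[\xi,\zeta],v\rangle=0.\]
Hence $q_v(\xi,\zeta):=b(J_\xi,J_\zeta)(0)$ is a symmetric form on $\mathfrak a$. By \eqref{square} it is non-decreasing along orbits.
The number of its positive eigenvalues is a $\Gamma$-invariant Borel function of $v$. By Lemma \ref{monotone} this number is constant along the orbit of
almost every $v$.

Fix such a $v$, let $a$ be a bound for $\|S\|$ along $\ga_v|_{[-1,1]}$, and put
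\[c=e^{-2a},\qquad p(\xi,\zeta)=\langle DJ_\xi(0),DJ_\zeta(0)\rangle.\]
By \eqref{adjoint} we have $|DJ_\xi(t)|^2\geq c\,|DJ_\xi(0)|^2$ for $|t|\leq1$. So \eqref{square} gives
\[q_{\phi_{-1}v}\leq q_v-cp\leq q_v+cp\leq q_{\phi_1v}.\]
Thus $q_v-cp$ and $q_v+cp$ have the same number of positive eigenvalues.

The kernel of $p$ is contained in that of $q_v$. On the quotient of $\mathfrak a$ by this kernel, $p$ is an inner product and
$q_v=p(T\cdot,\cdot)$ with $T$ self-adjoint. We have just seen that $T$ has no eigenvalue in $(-c,c)$. Given $\xi$, let $\zeta$ represent $T\xi$.
At $t=0$ we then have $|DJ_\zeta|\geq c\,|DJ_\xi|$, while
\[|DJ_\zeta|^2=q_v(\xi,\zeta)=q_v(\zeta,\xi)=\langle DJ_\zeta,J_\xi\rangle\leq|DJ_\zeta|\,|J_\xi|.\]
It follows that $c\,|DJ_\xi|\leq|J_\xi|$, and so
\[|\nabla_v\xi|\leq(a+e^{2a})\,|\xi-\langle\xi,v\rangle v|.\]
The constant $a$ can be chosen locally uniformly in $v$. By continuity an inequality of this form holds for every $v\in SN$.
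Taking $v=\xi/|\xi|$ where $\xi\neq0$, we get $\nabla_\xi\xi=0$. Since the gradient of $|\xi|^2$ is $-2\nabla_\xi\xi$, the length of $\xi$ is constant.

We may suppose that $|\xi|=1$. Let $\rho_t$ be the flow of $\xi$. Its orbits are geodesics, so for $w\perp\xi(x)$ the field $J(t)=d\rho_t(w)$ is a normal
Jacobi field along the orbit of $x$, with $\dot J=\nabla_J\xi$. As $S$ and $\xi$ are invariant under the isometries $\rho_t$, the function $b(J,J)$ is constant.
By \eqref{square}, $\nabla_w\xi=Sw$. Thus $\nabla\xi$ is both symmetric and skew symmetric on $\xi^\perp$, and $\xi$ is parallel.
\end{proof}

\subsection{Proof of Theorem B} Let $N_1$ be a non-flat irreducible de Rham factor of $\M$. After passing to a finite covering of $M$ we may assume that
$\pi_1(M)$ preserves each factor. Let $\mathfrak g$ be the Lie algebra of Killing fields of $N_1$, regarded as fields on $\M$. The group $\pi_1(M)$ acts on
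$\mathfrak g$ by automorphisms. We assume that $\mathfrak g\neq0$ and show that $N_1$ is symmetric.

If $\mathfrak g$ had a non-zero radical, the last non-zero term of the derived series of the radical would be an abelian algebra normalized by $\pi_1(M)$.
By Proposition \ref{abelian}, $N_1$ would then carry a non-zero parallel field, which is impossible. So $\mathfrak g$ is semisimple.

Let $\kappa$ be its Killing form and take a basis with $\kappa(\xi_i,\xi_j)=\varepsilon_i\delta_{ij}$, $\varepsilon_i=\pm1$. The tensor
\[K(v,v):=\sum_i\varepsilon_i\langle\xi_i,v\rangle^2\]
does not depend on the basis, so it descends to $M$. Each $\langle\xi_i,v\rangle$ is a first integral, so $K$ is a Killing tensor.
By Theorem C it is parallel. Since $N_1$ is irreducible, the restriction of $K$ to $N_1$ is a constant multiple of the metric.

Choose $x\in N_1$ at which some element of $\mathfrak g$ does not vanish, and let $\mathfrak k$ be the isotropy algebra at $x$. The isotropy group is compact,
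so $\kappa$ is negative definite on $\mathfrak k$. Hence $\mathfrak g=\mathfrak k\oplus\mathfrak m$, where $\mathfrak m\neq0$ is the $\kappa$-orthogonal complement,
and evaluation at $x$ is injective on $\mathfrak m$. Computing $K$ in a basis adapted to this splitting, we see that $K_x$ has the same rank and signature as
$\kappa|_{\mathfrak m}$. Therefore the multiple is non-zero, $\dim\mathfrak m=\dim N_1$, and $\kappa|_{\mathfrak m}$ is definite.
The orbit of $x$ under the identity component of the isometry group is then open and closed, so $N_1$ is homogeneous.

If $\kappa|_{\mathfrak m}$ were negative definite, this identity component would be compact. That is impossible, since $N_1$ is not compact.
So $\kappa|_{\mathfrak m}$ is positive definite. A compact subgroup of the adjoint group lies in a maximal compact subgroup. Hence there is a Cartan
decomposition $\mathfrak g=\mathfrak k'\oplus\mathfrak p$ with $\mathfrak k\subset\mathfrak k'$, see \cite[Chapter VI]{Hel}. The signature of $\kappa$ forces
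$\mathfrak k=\mathfrak k'$ and $\mathfrak m=\mathfrak p$. As $N_1$ is simply connected, it is a symmetric space of non-compact type.

\qed

\section{Proof of Theorem C}

Let $N=\M$ and $\Gamma=\pi_1(M)$. We lift the Killing tensor $K$ to $N$ and also regard it as a field of symmetric endomorphisms. The polarized Killing equation is
\begin{equation}\label{killing}
(\nabla_vK)(w,z)+(\nabla_wK)(z,v)+(\nabla_zK)(v,w)=0.
\end{equation}
For the polynomial integral $P(v)=\frac12\langle Kv,v\rangle$ we have
\[Z(v)=Kv-\langle Kv,v\rangle v,\qquad\dot Z(v)=(\nabla_vK)v.\]
By Lemma \ref{integrals}(1),
\begin{equation}\label{eigen}
(\nabla_vK)v=0\quad\mbox{for every eigenvector }v.
\end{equation}
Together with \eqref{killing} this gives $(\nabla_zK)(v,v)=0$ for all $z$ and all eigenvectors $v$. So the eigenvalues are locally constant on the open dense
set where their multiplicities are locally constant. The coefficients of the characteristic polynomial are smooth, and hence they are constant on $N$.
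Thus $TN$ is an orthogonal sum of smooth eigenbundles with constant eigenvalues. We may assume that there are at least two of them.

Let $E$ be an eigenbundle, with eigenvalue $\la$. Every local section $v$ of $E$ satisfies
\begin{equation}\label{nablaK}
(\nabla_zK)v=(\la-K)\nabla_zv.
\end{equation}

\begin{Lemma}\label{frobenius} The distribution $E^\perp$ is integrable.
\end{Lemma}

\begin{proof} Let $\Sigma\subset SN$ be the unit sphere bundle of $E$. For $v\in\Sigma$ the Jacobi field $Z(\phi_tv)$ vanishes identically, by \eqref{eigen}.
So $\Sigma$ is invariant under the flow. It has zero Liouville measure, and we first construct an invariant measure on it.

The submanifold $\Sigma$ consists of critical points of $P|_{SN}$. Its normal bundle is represented by the vertical vectors in $E^\perp$, on which the Hessian of
$P$ is $K-\la$. This Hessian is non-degenerate and invariant under the flow, so it defines an invariant density on the normal bundle. Dividing $\mu$ by this
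density gives an invariant measure $\nu$ on $\Sigma$. The determinant of $(K-\la)|_{E^\perp}$ is constant. Hence $\nu$ is a constant multiple of the product of the
Riemannian volume and the standard measures on the unit spheres of $E$. In particular $\nu$ has full support and is finite on $\Sigma/\Gamma$.

Next we attach a space of Jacobi fields to each $v\in\Sigma$. Consider the vector bundle over $SN$ whose fibre at $v$ is the space of normal Jacobi fields along $\ga_v$.
The initial data $(Z,\dot Z)$ define a section of this bundle which is invariant under $\phi$ and $\Gamma$ and vanishes on $\Sigma$. Let $W_v$ be the image of its
derivative at $v\in\Sigma$. The family $W$ is invariant under $\phi$ and $\Gamma$.

To compute $W_v$ it suffices to differentiate in the vertical directions $w\in E^\perp$. This gives the Jacobi fields with
\[J(0)=(K-\la)w,\qquad\dot J(0)=(\nabla_wK)v+(\nabla_vK)w.\]
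So $J\mapsto J(0)$ maps $W_v$ isomorphically onto $E^\perp$. Extend $v$ to a local section of $E$. By \eqref{killing} and \eqref{nablaK},
\[\langle\dot J(0),z\rangle=-(\nabla_zK)(v,w)=\langle\nabla_zv,J(0)\rangle.\]
If $J_1,J_2\in W_v$ and $z_1,z_2$ are local sections of $E^\perp$ extending $J_1(0),J_2(0)$, it follows that
\[\omega(J_1,J_2)=\langle\nabla_{z_2}v,z_1\rangle-\langle\nabla_{z_1}v,z_2\rangle=\langle v,[z_1,z_2]\rangle.\]
We must therefore show that $\omega$ vanishes on $W_v$. By continuity it is enough to do so for $\nu$-almost every $v$.

Write $\beta_t(J)=b(J,J)(t)$ for $J\in W_v$. Apply Lemma \ref{integrals}(2) at the unit vector in the direction of $v+\epsilon w$, divide by $\epsilon^2$ and let
$\epsilon\to0$. We get $\langle\dot J(0),J(0)\rangle\geq\langle S_sJ(0),J(0)\rangle$ for all $s>0$. Letting $s\to\infty$ gives $\beta_0\geq0$, and by invariance
\[\beta_t\geq0\quad\mbox{on }W_v\mbox{ for all }t\in\re.\]

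Let $W^0_v$ be the kernel of $\omega|_{W_v}$. We claim that
\begin{equation}\label{null}
J\in W_v,\ \ \beta_t(J)=0\mbox{ for some }t\quad\Longrightarrow\quad J\in W_v^0.
\end{equation}
Indeed, $\beta_\tau(J)$ is non-negative and non-decreasing in $\tau$, so it vanishes for $\tau\leq t$. By \eqref{square} and \eqref{adjoint}, $DJ\equiv0$.
Moreover $J$ lies in the kernel of the semidefinite form $\beta_t$. So for every $J_1\in W_v$ we have $b(J,J_1)+b(J_1,J)=0$ at time $t$.
The first term is zero because $DJ=0$. Hence both terms vanish, and $\omega(J,J_1)=0$.

Suppose that $W_v\neq W_v^0$. On the symplectic vector space $W_v/W_v^0$ define quadratic forms
\[\bar\beta_t([J]):=\min_{J_0\in W_v^0}\beta_t(J+J_0).\]
The minimum exists because $\beta_t$ is semidefinite, and $\bar\beta_t$ is positive definite by \eqref{null}. Let $s<t$, take a non-zero class, and let $J$ be a
representative which realizes the minimum at time $t$. By \eqref{null}, $DJ$ is not identically zero, and by \eqref{adjoint} it never vanishes. Thus
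\[\bar\beta_s([J])\leq\beta_s(J)=\beta_t(J)-\int_s^t|DJ|^2\,d\tau<\bar\beta_t([J]).\]

Let $F(v)$ be the determinant of $\bar\beta_0$ in a symplectic basis, and put $F(v)=0$ if $W_v=W_v^0$. This is a $\Gamma$-invariant Borel function on $\Sigma$.
It vanishes along the orbits with $W=W^0$, and it is strictly increasing along all the others. By Lemma \ref{monotone}, $W_v=W_v^0$ for $\nu$-almost every $v$.
\end{proof}

We can now finish the proof. By \eqref{eigen} and \eqref{nablaK}, $\nabla_vv$ is a section of $E$ whenever $v$ is. Let $v,v'$ be sections of $E$ and let $z$ be a
section of another eigenbundle. Polarization gives $\langle\nabla_vv'+\nabla_{v'}v,z\rangle=0$. Lemma \ref{frobenius}, applied to the eigenbundle of $z$, gives
$\langle\nabla_vv'-\nabla_{v'}v,z\rangle=0$. Hence
\[\langle\nabla_vv',z\rangle=-\langle\nabla_vz,v'\rangle=0.\]

Finally let $v,w,z$ be sections of three different eigenbundles. The expression $\langle\nabla_vw,z\rangle$ is symmetric in its first two arguments by
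Lemma \ref{frobenius}, and it is skew symmetric in the last two. So it vanishes. Every eigenbundle is therefore parallel, and so is $K$.

\qed

\section{Appendix}

Here we prove two known facts which were used above, see \cite{KPV} for the first and \cite{PTV} for the second.

\subsection{Invariance of the density}

\begin{Lemma}\label{density} In a complete D'Atri space, $f_{\phi_sv}=f_v$ for all $s\in\re$.
\end{Lemma}

\begin{proof} On any manifold, constancy of the Wronskian gives $A_{-\phi_tv}(t)=A_v^*(t)$, and so $f_{-\phi_tv}(t)=f_v(t)$.
In a D'Atri space $f_{-v}(t)=f_v(t)$ for all $t$, by analyticity. Hence the analytic function $h(s,t):=f_{\phi_sv}(t)$ satisfies
$h(s+t,t)=h(s,t)$. Write $h(s,t)=\sum a_j(s)t^j$ near $t=0$. If $a_j$ were the first non-constant coefficient, we would have
\[0=h(s+t,t)-h(s,t)=a_j'(s)\,t^{j+1}+O(t^{j+2})\]
for all $s$, which is absurd. So $h$ does not depend on $s$.
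\end{proof}

\subsection{Curvature invariants as coordinates}

\begin{Lemma}\label{coordinates} If $N$ is analytic and has a discrete isometry group, then there are $n$ curvature invariants whose differentials are
independent at some point.
\end{Lemma}

\begin{proof} Suppose that all curvature invariants take the same values at $x$ and $x'$. By Weyl's theorem, complete contractions span the $O(n)$-invariant
polynomials in $(R,\nabla R,\dots,\nabla^jR)$, and invariant polynomials separate the orbits of a compact group. So for each $j$ there is a linear isometry
$T_xN\to T_{x'}N$ which matches these tensors. By compactness one linear isometry $L$ does so for all $j$. The Taylor series of the metric in normal coordinates is
determined by the tensors $\nabla^jR$ at the origin. By analyticity, $\exp_{x'}\circ L\circ\exp_x^{-1}$ is then an isometry of $N$ taking $x$ to $x'$.

Now suppose that the maximal rank of the differentials of the curvature invariants is less than $n$. Through a point where this rank is attained there is a non-constant curve
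along which all the invariants are constant. This curve lies in one orbit of the isometry group. But the orbits of a discrete isometry group are countable.
\end{proof}

\end{document}
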